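\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cpx}{\mathbb{K}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\win}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\Low}{Low}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\title{On Computing Sparse Rank, Optimal Cycles and Persistence\\
Deterministically in Less than Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

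\begin{abstract}
Betti numbers, optimal homologous cycles and persistence diagrams are computed by linear algebra on sparse matrices. The known hardness results for these problems are, in turn, reductions from sparse linear algebra. Randomized algorithms have exploited sparsity since 1986. For deterministic algorithms, the best bound for the rank of a sparse $n\times n$ matrix over a finite field has remained that of the dense case, namely the matrix multiplication time $O(n^\omega)$. Our main result is a deterministic algorithm that reduces any matrix with $\Ot(n)$ non-zeros, in a prescribed order of rows and columns, using $\Ot(n^{3-1/(\omega-1)})$ field operations. This exponent is smaller than $\omega$ whenever $\omega>2$. The rank, kernel, determinant and inverse, and the solutions of singular systems, are obtained at the same cost. From this we deduce the same deterministic bound for Betti numbers, lexicographic-optimal and bottleneck-optimal cycles, and persistent homology with generators, for every simplicial complex with $n$ simplices. The proof replaces the random preconditioner of the block Krylov method by one that is constructed during the elimination.
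\end{abstract}

\section{Introduction}

Homology describes the holes of a space in terms of linear algebra. For a simplicial complex, the Betti numbers count these holes, and they are determined by the ranks of the boundary matrices. Applications usually ask for more. One may want to know when a hole appears and disappears in a growing complex, which is the subject of persistent homology. One may also want to locate a hole by a cycle that is optimal in its homology class. For the lexicographic and bottleneck notions of optimality, as for persistence, the answer is found by Gaussian elimination on a boundary matrix whose rows and columns come in a prescribed order.

A complex with $n$ simplices has boundary matrices with only $O(n\log n)$ non-zero entries. Elimination, however, may fill them in, and the best deterministic bound for all of these problems has been the time $O(n^\omega)$ needed to multiply two dense matrices.

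There is evidence that the difficulty lies in the linear algebra rather than in the topology. Edelsbrunner and Parsa~\cite{EP14} reduced the rank of a sparse matrix to the computation of Betti numbers. Chambers, Parsa and Schreiber~\cite{CPS22} reduced three problems on sparse $n\times n$ matrices to problems on 3-manifolds of size $O(n^2)$ in $\R^3$. Solving a linear system reduces to finding a bottleneck-optimal cycle, finding a maximal independent set of columns reduces to finding persistent generators, and rank reduces to the persistence diagram. They point out that these reductions are informative for deterministic algorithms, for which they knew of no bound below $n^\omega$. This leads to the question that we answer here: can a deterministic algorithm gain a polynomial factor from sparsity alone?

\subsection{Contributions}

We show that it can. Throughout the paper, let
\[
  \theta=\frac{\omega-2}{\omega-1},
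  \qquad\text{so that}\qquad
  2+\theta=3-\frac1{\omega-1}=\omega-\frac{(\omega-2)^2}{\omega-1}.
\]
Our main result, Theorem~\ref{t:main}, concerns an arbitrary $n\times n$ matrix $A$ that can be applied to a vector in $O(\mu)$ operations, where $n\le\mu\le n^{\omega-1}$. It computes the decomposition $R=AV$ used in persistent homology, with both $R$ and $V$ written out, \emph{deterministically} in $\Ot(n^2\mu^\theta)$ operations. There is no assumption on the rank of $A$ or on the positions of its non-zeros, and the field may be $\Z_2$.

For sparse matrices the cost is $\Ot(n^{2+\theta})$. It compares with the previous deterministic bound as follows.
\begin{center}
\begin{tabular}{lll}
matrix multiplication used & previous bound & this paper\\ \hline
classical & $O(n^3)$ & $\Ot(n^{2.5})$\\
Alman et al.~\cite{ADW25} & $O(n^{2.372})$ & $O(n^{2.271})$\\
recent preprints~\cite{Ope26,ABZ26} & $O(n^{2.25+\varepsilon})$ & $O(n^{2.2+\varepsilon})$
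\end{tabular}
\end{center}
The bound applies to all three matrix problems used in~\cite{CPS22}, and also to the kernel, determinant and inverse (Corollary~\ref{c:linalg}). It applies to the topological problems as well, for complexes of size $n$ in any dimension. These include lex-optimal cycles and bases (Theorem~\ref{t:lex}), and Betti numbers, persistence diagrams and persistent generators (Corollary~\ref{c:pers}). We are not aware of an earlier deterministic algorithm with exponent below $\omega$, even for the rank of a sparse matrix over $\Z_2$.

The algorithm eliminates $s$ columns at a time. For each group it solves $s$ linear systems in the current pivot submatrix by a block Krylov method. This requires a certain block Hankel matrix to be nonsingular, which is normally arranged by random scaling. Searching for a good scaling directly is too slow, since testing one candidate costs as much as processing the whole group.

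Instead, we give each of the $s$ new rows and $s$ new columns its own scaling factor. We show that a choice of factors is good if $N+\diag(\lambda_1I,\dots,\lambda_{2s}I)$ is nonsingular, where the $\lambda_i$ are the reciprocals of the factors and $N$ is a structured matrix that does not depend on them. A single block elimination on $N$ then finds all the factors, because each $\lambda_i$ only has to make one small pivot block nonsingular.

We do not reach the near-quadratic time that Monte Carlo algorithms achieve for the rank. The result is also a worst-case bound, and we make no claim about speed in practice.

\subsection{Related work}

Wiedemann~\cite{Wie86} gave randomized near-quadratic algorithms for sparse systems and rank over finite fields; see also~\cite{KS91}, and~\cite{Cop94} for the block version. His paper includes a deterministic near-quadratic algorithm for one \emph{nonsingular} system. Mohapatra~\cite{Moh26} recently treated systems of constant corank deterministically, and uses random preconditioning in the general case. Boundary matrices often have corank proportional to their size. Khichane and Neiger~\cite{KN26} removed randomness from the fastest solvers for matrices of small displacement rank, a class that does not contain general sparse matrices.

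The closest work to ours is that of Eberly, Giesbrecht, Giorgi, Storjohann and Villard~\cite{EGGSV07}. They compute the inverse, rank and kernel of a sparse matrix by Las Vegas algorithms in expected time $\Ot(n^{2+\theta})$. Casacuberta and Kyng~\cite{CK22} lowered that randomized exponent using rectangular matrix multiplication. We attain the exponent of~\cite{EGGSV07} without randomness, and we also respect the order of the rows and columns.

We take three ideas from~\cite{EGGSV07}: the projection made of stacked identity matrices, the two-sided diagonal scaling, and the observation that the Krylov matrices stay nonsingular when a new block is scaled by zero. There, the observation proves that a good scaling exists. Our contribution is to find one quickly (Lemmas~\ref{l:shift} and~\ref{l:extend}). For this we adapt the recursion of Morf~\cite{Mor80} and Bitmead and Anderson~\cite{BA80}, and we use the feedback formula of linear systems theory. Fixing variables one at a time while keeping a matrix nonsingular, and postponing the resulting updates, are familiar from matrix completion and algebraic matching algorithms~\cite{HKM05,Har09}.

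Persistence was first computed in matrix multiplication time by Milosavljevi\'c, Morozov and Skraba~\cite{MMS11}. Cohen-Steiner, Lieutier and Vuillamy~\cite{CLV20} obtained lex-optimal cycles from matrix reduction in cubic time. Morozov and Skraba~\cite{MS24} compute the reduced matrices, and hence cycle representatives, in $O(n^\omega)$ time; our outer loop is a block elimination of the same kind. Chen and Kerber~\cite{CK13} used rank computations, including randomized sparse ones, to obtain output-sensitive bounds. Near-linear algorithms exist in special cases, such as height functions on complexes in $\R^3$~\cite{Dey19} and lex-optimal cycles on closed orientable surfaces~\cite{CPS22}.

\section{Background}

We fix our notation and collect the facts on structured matrices that we need. For the topological notions, see~\cite{EH10}.

\subparagraph{Model of computation}
The field $\F$ is either finite, or infinite with a means of listing distinct elements at unit cost. We count arithmetic operations and zero tests in $\F$. For a fixed finite field, our bounds are also bounds on the running time. The notation $\Ot$ hides polylogarithmic factors.

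We let $\omega\in(2,3]$ be any number such that $n\times n$ matrices over $\F$ can be multiplied in $O(n^\omega)$ operations. Inversion has the same cost, and a rank factorization of an $m\times s$ matrix with $m\ge s$ costs $O(ms^{\omega-1})$~\cite{BH74,IMH82}. The characteristic polynomial of an $\ell\times\ell$ matrix costs $O(\ell^3)$, by reduction to Hessenberg form. These algorithms, and all algorithms below, are deterministic.

For a matrix $M$, we write $M_j$ for its $j$-th column and $M[P]$ for the submatrix formed by a list $P$ of rows. We write $M[P,Q]$ if the columns are also restricted to $Q$. For a non-zero vector $x$, the \emph{pivot} $\low(x)$ is the largest index at which $x$ is non-zero.

\subparagraph{Homology}
The \emph{size} of a simplicial complex $\cpx$ is its number of simplices. We denote the boundary map on $d$-chains with coefficients in $\F$ by $\partial_d$. The cycles are $\mathsf Z_d=\ker\partial_d$, the boundaries are $\mathsf B_d=\operatorname{im}\partial_{d+1}$, and the homology group is $\mathsf H_d=\mathsf Z_d/\mathsf B_d$. A $d$-simplex has $2^{d+1}-1$ non-empty faces. Hence a complex of size $n$ has dimension $O(\log n)$, and its boundary matrices have $O(n\log n)$ non-zeros in total.

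\subparagraph{Displacement rank}
Let $J$ denote the square matrix, of the appropriate size, with ones just below the diagonal and zeros elsewhere. For a possibly rectangular matrix $X$, put
\[
  \nabla X=X-JXJ^T,\qquad \dr X=\rank\nabla X .
\]
The number $\dr X$ is the \emph{displacement rank} of $X$~\cite{KKM79}. A \emph{generator} of $X$ of length $\alpha$ is a pair $(U,W)$ of matrices with $\alpha$ columns such that $\nabla X=UW^T$. It determines $X$ through the recurrence $X_{ab}=(\nabla X)_{ab}+X_{a-1,b-1}$. The pair $(W,U)$ is a generator of $X^T$.

We use the following case of the deterministic multiplication theorem of Bostan, Jeannerod, Mouilleron and Schost~\cite{BJMS17}, which builds on~\cite{BJS08}.

\begin{lemma}[\cite{BJMS17}]\label{l:mult}
Let $X$ be an $m\times m'$ matrix given by a generator of length $\alpha\le\min(m,m')$. Its product with any $m'\times\beta$ matrix can be computed in
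$\Ot\big(\max(m,m')\min(\alpha,\beta)^{\omega-2}\max(\alpha,\beta)\big)$ operations.
\end{lemma}

In our use, $\alpha$ and $\beta$ are $O(s)$, where $s$ is a block size to be chosen later. We call a generator \emph{short} if its length is $O(s)$, with an absolute constant. The next lemma is standard.

\begin{lemma}\label{l:calc}
Consider matrices whose dimensions are at most $m$.
\begin{enumerate}
\item We have $\dr(X+Y)\le\dr X+\dr Y$, $\dr(XY)\le\dr X+\dr Y+1$ and $\dr(X^{-1})\le\dr X+2$. Taking a contiguous submatrix, or surrounding a matrix by zeros, increases the displacement rank by $O(1)$.
\item For each of these operations except inversion, a generator of minimum length for the result can be computed from short generators of the operands in $\Ot(ms^{\omega-1})$ operations.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ and $e'$ be the first and last unit vectors, so that $JJ^T=I-ee^T$ and $J^TJ=I-e'e'^T$. Sums are immediate. For products we have
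\[
  \nabla(XY)=(\nabla X)Y+JXJ^T(\nabla Y)-JXe'e'^TYJ^T .
\]
This gives the rank bound, and it gives a generator once $X$ and $Y^T$ have been applied to $O(s)$ vectors by Lemma~\ref{l:mult}. Taking a contiguous submatrix and adding zeros are multiplications on both sides by Toeplitz matrices, which have displacement rank at most two.

For square $X$, the identities
\[
  XJ-JX=(\nabla X)J-JXe'e'^T,\qquad \nabla X=(XJ-JX)J^T+Xee^T
\]
show that $\dr X$ and $\rank(XJ-JX)$ differ by at most one. The latter rank is the same for $X$ and $X^{-1}$, since $X^{-1}(XJ-JX)X^{-1}=JX^{-1}-X^{-1}J$.

Finally, we can minimize the length of a short generator $(U,W)$ in $O(ms^{\omega-1})$ operations. Take rank factorizations $U=U'U''$ and $WU''^T=W'W''$. Then $(U'W''^T,W')$ generates the same matrix, and both of its members have independent columns.
\end{proof}

We always keep generators at minimum length. Note that a product $UW^T$ of two matrices with $O(s)$ columns has the short generator $\big((U,\,-JU),(W,\,JW)\big)$.

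\subparagraph{Matrices from power series}
Let $G(z)=\sum_{t\ge0}g_tz^t$ be a power series whose coefficients are $p\times q$ matrices, and set $g_t=0$ for $t<0$. For intervals of integers $\cI$ and $\cI'$, we define a matrix $G\win{\cI}{\cI'}$ over $\F$. Its rows are indexed by $\{1,\dots,p\}\times\cI$ and its columns by $\{1,\dots,q\}\times\cI'$, both in lexicographic order. Its entries are
\[
  G\win{\cI}{\cI'}_{(a,i),(b,t)}=(g_{i-t})_{ab}.
\]
This is a $p\times q$ array of Toeplitz matrices. Its image under $\nabla$ vanishes outside the $p$ rows with $i=\min\cI$ and the $q$ columns with $t=\min\cI'$. We can therefore read off a generator of length $p+q$ from the coefficients, in time proportional to the size of that generator.

If an interval $\cL$ contains $\cI$ and $\cI'$, then
\begin{equation}\label{e:hom}
  (GG')\win{\cI}{\cI'}=G\win{\cI}{\cL}\;G'\win{\cL}{\cI'} .
\end{equation}
Indeed, the coefficient of $z^{i-t}$ in $GG'$ is $\sum_{t\le u\le i}g_{i-u}g'_{u-t}$, and every such $u$ lies in $\cL$.

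\section{Optimal cycles and matrix reduction}

\subsection{Problem definitions}

Suppose that the $d$-simplices of $\cpx$ have distinct positive weights, and number them by increasing weight. For two chains we write $c<_Lc'$ if the heaviest simplex that lies in exactly one of their supports lies in the support of $c'$. Over $\Z_2$, this is the lexicographic order of~\cite{CLV20,CPS22}.

\subparagraph{Optimal homologous cycles}
Given $\zeta\in\mathsf Z_d$, the \emph{lex-optimal} cycle is the smallest element of $\zeta+\mathsf B_d$. A \emph{bottleneck-optimal} cycle is an element of $\zeta+\mathsf B_d$ whose heaviest simplex is as light as possible. A lex-optimal cycle has this property, so it suffices to solve the first problem.

\subparagraph{Optimal basis}
A \emph{lex-optimal basis} of $\mathsf H_d$ is obtained by repeatedly choosing a smallest cycle whose class is outside the span of the classes chosen so far.

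\subparagraph{Exhaustive reduction}
Let $M$ be a matrix with independent columns. Following the terminology of~\cite{MS24}, its \emph{exhaustive reduction} is a matrix $C=MV$ such that $V$ is unit upper triangular and each column of $C$ vanishes at the pivots of all earlier columns.

\subsection{Reducing a block of columns}

\begin{lemma}\label{l:block}
The exhaustive reduction $C$ of $M$ exists and is unique. Let $M'$ consist of the first $r$ columns of $M$, let $M''$ consist of the next $s$ columns, and put $P=(\low C_1,\dots,\low C_r)$. Then $M'[P]$ is nonsingular, and the columns $C_{r+1},\dots,C_{r+s}$ form the exhaustive reduction of
\begin{equation}\label{e:schur}
  S=M''-M'\,M'[P]^{-1}M''[P].
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $C_1,\dots,C_r$ have been determined. Their restriction to the rows $P$, in the listed order, is lower triangular with non-zero diagonal. It equals $M'[P]$ times a unit triangular matrix, so $M'[P]$ is nonsingular. Thus exactly one vector of $M_{r+1}+\spn(M_1,\dots,M_r)$ vanishes on $P$, and it is non-zero by independence. This proves existence and uniqueness by induction.

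The columns of $S$ are independent and vanish on $P$. Appending the exhaustive reduction of $S$ to $C_1,\dots,C_r$ therefore gives an exhaustive reduction of $(M',M'')$. Uniqueness completes the proof.
\end{proof}

Applying the lemma recursively to the two halves of the columns reduces a dense $m\times s$ matrix in $O(ms^{\omega-1})$ operations. Uniqueness also shows that the reduction does not change when the field is extended.

For an arbitrary matrix $A$, we use the matrix $M=\binom{I}{A}$, whose columns are always independent. Its exhaustive reduction has the form
\[
  C=\begin{pmatrix}V\\R\end{pmatrix},\qquad R=AV,
\]
and we call $(R,V)$ the \emph{reduction of $A$}. The columns of $C$ have distinct pivots, and hence so do the non-zero columns of $R$. If $R_i=0$, then the pivot of $C_i$ is row $i$ of $V$. Consequently,
\begin{equation}\label{e:positive}
  R_i=0\quad\Longrightarrow\quad V_{ij}=0\ \text{ for all } j\ne i .
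\end{equation}

\section{A deterministic algorithm for sparse matrices}\label{s:algorithm}

In this section $A$ is an $n\times n$ matrix that can be applied to a vector in $O(\mu)$ operations, where $n\le\mu\le n^{\omega-1}$. We set
\[
  s=\lceil\mu^{1/(\omega-1)}\rceil,\qquad k=\lceil n/s\rceil .
\]
After appending zero rows and columns to $A$, we may assume that $n=ks$. Since $\omega\le3$, we have $k=O(\sqrt n)$. Therefore
\begin{equation}\label{e:budget}
  ns^{\omega-1}=O(n\mu)\qquad\text{and}\qquad sk^3=O(n^2)=O(n\mu).
\end{equation}
The algorithm has $k$ rounds, and our goal is to perform each in $\Ot(n\mu)$ operations. By~\eqref{e:budget}, this allows a constant number of uses of Lemmas~\ref{l:mult} and~\ref{l:calc} on matrices of dimension $O(n)$ with short generators. We assume for now that $|\F|\ge2k+1$.

\subparagraph{Regular matrices}
Let $B$ be a $js\times js$ matrix, and let $E$ be the $js\times s$ matrix made of $j$ stacked copies of $I_s$. With $\cI_j=\{0,\dots,j-1\}$, define
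\[
  G_B(z)=E^T(I-zB)^{-1}E=\sum_{t\ge0}E^TB^tE\,z^t,
  \qquad
  \cH(B)=G_B\win{\cI_j}{-\cI_j}.
\]
Up to the order of its rows and columns, $\cH(B)$ is a block Hankel matrix. It is the product of two square Krylov matrices,
\[
  \cH(B)=K'(B)\,K(B).
\]
Here row $(a,i)$ of $K'(B)$ is row $a$ of $E^TB^i$, and column $(b,-t)$ of $K(B)$ is column $b$ of $B^tE$, for $i,t\in\cI_j$.

We call $B$ \emph{regular} if both $B$ and $\cH(B)$ are nonsingular. A \emph{certificate} for a regular $B$ is a generator of $\cH(B)^{-1}$ of minimum length. By Lemma~\ref{l:calc}, this length is at most $2s+2$, whatever the value of $j$. The empty matrix is regular. We write $B\oplus0$ for $B$ with $s$ zero rows and $s$ zero columns appended.

\subparagraph{Algorithm}
Let $M=\binom IA$ and let $C$ be its exhaustive reduction. At the start of round $j$, for $j=0,\dots,k-1$, let $M'$ denote the first $js$ columns of $M$ and $M''$ the next $s$ columns. We maintain the following data, all empty when $j=0$:
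\begin{itemize}
\item the first $js$ columns of $C$ and the list $P$ of their pivots;
\item nonsingular diagonal matrices $D$ and $D'$ such that $B=D\,M'[P]\,D'$ is regular;
\item a certificate for $B$.
\end{itemize}
The matrix $B$ is not written out. We apply it to a vector in $O(\mu)$ operations by scaling, padding with zeros, applying $M$, selecting the rows $P$, and scaling again. A round has four steps.
\begin{enumerate}
\item Compute a short generator of $\cH(B\oplus0)^{-1}$.
\item Compute $M'[P]^{-1}M''[P]=D'B^{-1}D\,M''[P]$, and then the matrix $S$ of~\eqref{e:schur}.
\item Reduce $S$ as a dense matrix. This gives the next $s$ columns of $C$. Append their pivots to $P$.
\item Extend $D$ and $D'$ by $s$ diagonal entries each, so that the enlarged matrix $B$ is regular, and compute its certificate.
\end{enumerate}

\subparagraph{Implementation of Steps 1 and 2}
The nonsingularity statement in the next lemma is the observation from~\cite{EGGSV07} mentioned in the introduction.

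\begin{lemma}\label{l:solve}
Let $B$ be a regular $js\times js$ matrix, $j\le k$, that is given with a certificate and can be applied to a vector in $O(\mu)$ operations. Then $\cH_0=\cH(B\oplus0)$ is nonsingular. In $\Ot(n\mu)$ operations we can compute a short generator of $\cH_0^{-1}$, and also $B^{-1}Y$ for any given $js\times s$ matrix $Y$.
\end{lemma}

\begin{proof}
If $j=0$ then $\cH_0=I_s$, so assume $j\ge1$. Up to permutations of columns and rows, respectively,
\[
  K(B\oplus0)=\begin{pmatrix}E&B\,K(B)\\ I_s&0\end{pmatrix},
  \qquad
  K'(B\oplus0)=\begin{pmatrix}E^T&I_s\\ K'(B)\,B&0\end{pmatrix}.
\]
The matrices $B$, $K(B)$ and $K'(B)$ are nonsingular. Hence so are these two matrices and their product $\cH_0$.

We have $G_{B\oplus0}=G_B+I_s$. Thus the entries of $\cH_0$ are given by the matrices $E^TB^tE$ for $t\le2j$. These require $O(js)$ applications of $B$ and $E^T$ to a vector, at a total cost of $O(n\mu)$.

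Define a matrix $\cH_1$ with the same index sets as $\cH_0$. Its entry at $((a,i),(b,t))$ is that of $\cH(B)$ if $i<j$ and $t>-j$. The entry is $1$ if $a=b$, $i=j$ and $t=-j$, and it is $0$ in all remaining cases. Viewing $I_s$ as a constant power series, we have
\[
  \cH_1^{-1}=I_s\win{-\cI_{j+1}}{-\cI_j}\;\cH(B)^{-1}\;I_s\win{\cI_j}{\cI_{j+1}}+\Pi,
\]
where $\Pi$ has ones at the $s$ positions $((a,-j),(a,j))$ and zeros elsewhere. Lemma~\ref{l:calc} gives a short generator of $\cH_1^{-1}$.

The difference $\cH_0-\cH_1$ vanishes outside the rows with $i\in\{0,j\}$ and the columns with $t=-j$. So we can write it explicitly as $UW^T$, where $U$ and $W$ have $3s$ columns. The Woodbury identity gives
\[
  \cH_0^{-1}=\cH_1^{-1}-\cH_1^{-1}U\,\big(I+W^T\cH_1^{-1}U\big)^{-1}\,W^T\cH_1^{-1}.
\]
The $3s\times3s$ matrix in parentheses has determinant $\det\cH_0/\det\cH_1\ne0$, and we invert it as a dense matrix. Lemmas~\ref{l:mult} and~\ref{l:calc} now give a short generator of $\cH_0^{-1}$.

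To find $B^{-1}Y$, compute $E^TB^iY$ for $0\le i\le j$. These are the rows of $K'(B\oplus0)\binom Y0$. By Lemma~\ref{l:mult} we can then compute
\[
  f=\cH_0^{-1}K'(B\oplus0)\binom Y0=K(B\oplus0)^{-1}\binom Y0 .
\]
Let $f_t$ be the $s\times s$ matrix formed by the rows $(b,-t)$ of $f$. The equation $K(B\oplus0)f=\binom Y0$ says that $f_0=0$ and $\sum_{t=1}^jB^tEf_t=Y$. Therefore $B^{-1}Y=\sum_{t=1}^jB^{t-1}Ef_t$. Horner's rule evaluates this sum with $O(js)$ applications of $B$ and $E$ to a vector.
\end{proof}

\subparagraph{Implementation of Step 4}
This step takes the place of the random choices. We first show how to make a structured matrix nonsingular by adding a non-zero multiple of the identity to each diagonal block. We then express the choice of scaling factors in this form.

\begin{lemma}\label{l:shift}
Let $N$ be a $p\ell\times p\ell$ matrix given by a short generator, where $p\le2s$ and $|\F|\ge\ell+2$. In $\Ot(p\ell s^{\omega-1}+p\ell^3)$ operations we can find non-zero $\lambda_1,\dots,\lambda_p\in\F$ such that
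\[
  \widehat N=N+\diag(\lambda_1I_\ell,\dots,\lambda_pI_\ell)
\]
is nonsingular, together with a short generator of $\widehat N^{-1}$.
\end{lemma}

\begin{proof}
We recurse on the number of diagonal blocks. If there is one block, we write out the $\ell\times\ell$ matrix $N$ and compute $\det(N+\lambda I_\ell)$. This is a monic polynomial of degree $\ell$ in $\lambda$, so one of any $\ell+1$ non-zero field elements is not a root. We choose such an element and invert the resulting matrix. The cost is $O(\ell^3)$.

Otherwise, split the blocks into two consecutive groups of nearly equal size, and write
\[
  N=\begin{pmatrix}N_{11}&N_{12}\\N_{21}&N_{22}\end{pmatrix}.
\]
A recursive call on $N_{11}$ fixes the $\lambda_i$ of the first group and returns the inverse $X$ of the shifted $N_{11}$. A second call, on $N_{22}-N_{21}XN_{12}$, fixes the remaining $\lambda_i$ and returns an inverse $Y$. The shifts of the second group are added only to $N_{22}$, so $Y^{-1}$ is the Schur complement of the upper left block of $\widehat N$. Hence $\widehat N$ is nonsingular, and we return
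\[
  \widehat N^{-1}=
  \begin{pmatrix}X+XN_{12}YN_{21}X&-XN_{12}Y\\-YN_{21}X&Y\end{pmatrix}.
\]
Outside the leaves of the recursion, all matrices are represented by generators of minimum length.

We must check that these lengths do not grow with the depth. Let $N$ and $\widehat N$ refer to the top-level call, with the values $\lambda_i$ that the procedure eventually chooses. The diagonal shift has displacement rank at most $p$, so $\dr\widehat N=O(s)$. Consider the call responsible for blocks $a+1,\dots,b$. By transitivity of Schur complements, its input plus its own shifts is the Schur complement of the leading $a\ell\times a\ell$ submatrix of $\widehat N$ within the leading $b\ell\times b\ell$ submatrix. The former submatrix is nonsingular, since its determinant is the product of the determinants obtained at the first $a$ leaves.

Thus the input and the output of every call are obtained from $\widehat N$ and a diagonal shift by a bounded number of the operations in Lemma~\ref{l:calc}. Their displacement ranks are $O(s)$, with a constant independent of the depth. The same then holds for the intermediate matrices of each call.

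By Lemma~\ref{l:calc}, a call of dimension $m$ that is not a leaf costs $\Ot(ms^{\omega-1})$, excluding its recursive calls. The dimensions on each level add up to at most $p\ell$. There are $O(1+\log p)$ levels and $p$ leaves, which gives the stated bound.
\end{proof}

\begin{lemma}\label{l:extend}
Let $B$ be a regular $js\times js$ matrix, $j<k$, given with a certificate. Let
$\left(\begin{smallmatrix}B&X\\Y&Z\end{smallmatrix}\right)$
be a nonsingular matrix of order $(j+1)s$ that can be applied to a vector in $O(\mu)$ operations. In $\Ot(n\mu)$ operations we can find nonsingular diagonal $s\times s$ matrices $\Gamma$ and $\Delta$ such that
\[
  B^+=\begin{pmatrix}B&X\Gamma\\ \Delta Y&\Delta Z\Gamma\end{pmatrix}
\]
is regular, together with a certificate for $B^+$.
\end{lemma}

\begin{proof}
The matrix $B^+$ is nonsingular for every nonsingular choice of $\Gamma$ and $\Delta$, so only $\cH(B^+)$ needs attention. We first isolate its dependence on the $2s\times2s$ diagonal matrix $\Lambda=\diag(\Gamma^{-1},\Delta^{-1})$.

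Let $Q=(I-zB)^{-1}$, and define matrices of power series by
$\binom{x_1}{x_2}=(I-zB^+)^{-1}\binom{E}{I_s}$. Then $G_{B^+}=E^Tx_1+x_2$, and
\[
  x_1=E+zBx_1+zX\Gamma x_2,\qquad x_2=I_s+z\Delta(Yx_1+Z\Gamma x_2).
\]
Substituting $u=\Gamma x_2$ and $v=x_2-I_s$ gives $x_1=Q(E+zXu)$ and
\[
  \Gamma^{-1}u=I_s+v,\qquad \Delta^{-1}v=zYQE+(zZ+z^2YQX)\,u .
\]
We introduce three power series, none of which depends on $\Lambda$:
\[
  F_1=\begin{pmatrix}zE^TQX&I_s\end{pmatrix},\qquad
  F_2=\begin{pmatrix}I_s\\zYQE\end{pmatrix},\qquad
  F_3=\begin{pmatrix}0&I_s\\zZ+z^2YQX&0\end{pmatrix}.
\]
The equations become $(\Lambda-F_3)\binom uv=F_2$ and $G_{B^+}=G_B+I_s+F_1\binom uv$. The constant term of $\Lambda-F_3$ is triangular with non-zero diagonal, so this power series is invertible. We conclude that
\begin{equation}\label{e:feedback}
  G_{B^+}=G_{B\oplus0}+F_1(\Lambda-F_3)^{-1}F_2 .
\end{equation}

Next we pass to matrices over $\F$. Let $\cL=\{-j,\dots,j\}$ and $\ell=2j+1$, and put
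\[
  \Phi_1=F_1\win{\cI_{j+1}}{\cL},\qquad
  \Phi_2=F_2\win{\cL}{-\cI_{j+1}},\qquad
  \Phi_3=F_3\win{\cL}{\cL}.
\]
If $\lambda_1,\dots,\lambda_{2s}$ are the diagonal entries of $\Lambda$, then
$\Lambda\win{\cL}{\cL}=\diag(\lambda_1I_\ell,\dots,\lambda_{2s}I_\ell)$.
Call this matrix $\Sigma$. By~\eqref{e:hom}, the matrix $\Sigma-\Phi_3$ is invertible, and~\eqref{e:feedback} becomes
\[
  \cH(B^+)=\cH_0+\Phi_1(\Sigma-\Phi_3)^{-1}\Phi_2,
\]
where $\cH_0=\cH(B\oplus0)$ is nonsingular by Lemma~\ref{l:solve}. Now define
\[
  N=\Phi_2\cH_0^{-1}\Phi_1-\Phi_3 .
\]
This matrix does not depend on $\Lambda$. By the Woodbury identity, if $N+\Sigma$ is nonsingular then so is $\cH(B^+)$, and
\begin{equation}\label{e:newcert}
  \cH(B^+)^{-1}=\cH_0^{-1}-\cH_0^{-1}\Phi_1(N+\Sigma)^{-1}\Phi_2\cH_0^{-1}.
\end{equation}

It remains to carry out the computation. Each of $B,X,Y,Z$ can be applied to a vector in $O(\mu)$ operations, so $X$ and $Z$ can be written out in $O(s\mu)$. We need the coefficients of $F_1,F_2,F_3$ up to $z^{2j}$. To get them, compute $B^tE$ and $B^tX$ for $t\le2j$, and apply $E^T$ and $Y$ to each of these $O(n)$ columns. This costs $O(n\mu)$.

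From the coefficients we read off short generators of $\Phi_1,\Phi_2,\Phi_3$, whose dimensions are $O(n)$. Lemmas~\ref{l:solve} and~\ref{l:calc} give short generators of $\cH_0^{-1}$ and $N$. We apply Lemma~\ref{l:shift} to $N$ with $p=2s$, which is allowed because $\ell+2\le2k+1\le|\F|$. Its cost is $\Ot(ns^{\omega-1}+sk^3)=\Ot(n\mu)$, by~\eqref{e:budget}. The reciprocals of the returned values are the diagonal entries of $\Gamma$ and $\Delta$. Finally, \eqref{e:newcert} and Lemma~\ref{l:calc} give the certificate.
\end{proof}

\subparagraph{Correctness}
Suppose that the maintained data are correct at the start of a round. Lemma~\ref{l:solve} performs Step~1 and solves the systems in Step~2. By Lemma~\ref{l:block}, Step~3 produces the next $s$ columns of $C$.

Let $P^+$ be the extended list of pivots. By Lemma~\ref{l:block} again, $T=(M',M'')[P^+]$ is nonsingular, and its upper left block is $M'[P]$. Therefore
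\[
  \diag(D,I_s)\;T\;\diag(D',I_s)
\]
is nonsingular and has upper left block $B$. Like $B$, it can be applied to a vector in $O(\mu)$ operations. Lemma~\ref{l:extend} performs Step~4, with $\diag(D,\Delta)$ and $\diag(D',\Gamma)$ as the new scalings. Thus the data are correct at the start of the next round, and after $k$ rounds we have all of $C$.

\begin{theorem}\label{t:main}
Let $A$ be an $n\times n$ matrix over $\F$ that can be applied to a vector deterministically in $O(\mu)$ operations, where $n\le\mu\le n^{\omega-1}$. There is a deterministic algorithm that computes the reduction $R=AV$ in
\[
  \Ot\big(n^2\mu^{(\omega-2)/(\omega-1)}\big)
\]
operations. In particular, if $A$ has $\Ot(n)$ non-zero entries, the cost is $\Ot(n^{3-1/(\omega-1)})$.
\end{theorem}

\begin{proof}
First let $|\F|\ge2k+1$. In each round, Lemmas~\ref{l:solve} and~\ref{l:extend} cost $\Ot(n\mu)$. Writing out $M''$ and forming $S$ take $O(s)$ further applications of $M$. The dense reduction of the $2n\times s$ matrix $S$ costs $O(ns^{\omega-1})=O(n\mu)$. The total over all rounds is $\Ot(kn\mu)=\Ot(n^2\mu/s)=\Ot(n^2\mu^\theta)$.

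If $|\F|<2k+1$, let $e$ be the least integer with $|\F|^e\ge2k+1$. Then $e=O(\log n)$ and $|\F|^e<(2k+1)^2=O(n)$. Exhaustive search with trial division finds an irreducible polynomial of degree $e$ in $\Ot(n^2)$ operations. We run the algorithm over the resulting extension field. Applying $A$ to a vector over the extension takes $e$ applications over $\F$, and all other costs grow by a polylogarithmic factor. By the uniqueness in Lemma~\ref{l:block}, the output is the reduction of $A$ over $\F$.
\end{proof}

\section{Reductions}

In this section we reduce the problems of the introduction to Theorem~\ref{t:main}. Rectangular matrices are made square by appending zero rows or columns, which are ignored in the output. We begin with the matrix problems.

\begin{corollary}\label{c:linalg}
For $A$ as in Theorem~\ref{t:main}, each of the following can be done deterministically in $\Ot(n^2\mu^\theta)$ operations.
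\begin{enumerate}
\item Compute the rank, the determinant, a basis of the kernel, and the lexicographically first maximal independent set of columns.
\item Given $b$, find a solution of $Ax=b$ or decide that there is none.
\item If $A$ is nonsingular, compute $A^{-1}Y$ for any given $n\times n$ matrix $Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
The non-zero columns of $R$ are independent, and the first $j$ columns of $R$ and of $A$ have the same span. Hence $R_j\ne0$ exactly when $A_j$ is outside the span of the earlier columns. This gives the rank and the independent set. The columns $V_j$ with $R_j=0$ form a basis of the kernel. We have $\det A=\det R$, and if $R$ has no zero column, then it is triangular after a permutation of its columns.

For the second statement, repeatedly cancel the pivot of $b$ with the column of $R$ that has the same pivot. If no such column exists, then $b$ is not in the image. Otherwise we reach $b=Ry$ in $O(n^2)$ operations, and $x=Vy$ is a solution.

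If $A$ is nonsingular, all pivots of $C$ lie in the lower half of $M$. The algorithm then ends with a certificate for a matrix $B$ that differs from $A$ by a row permutation and diagonal scalings. (For this statement we pad $A$ with an identity block.) Apply Lemma~\ref{l:solve} to the columns of $Y$, suitably permuted and scaled, in $k$ groups of $s$.
\end{proof}

The reductions of~\cite{CPS22} remain valid, but the three problems from which they start can now be solved deterministically in $\Ot(n^{2+\theta})$ operations. The same bound holds for the problems at which they end, when $n$ is the size of the complex.

\begin{theorem}\label{t:lex}
Let $\cpx$ be a simplicial complex of size $n$ with weights on its $d$-simplices, and let at most $n$ cycles of dimension $d$ be given. In $\Ot(n^{2+\theta})$ operations we can deterministically compute the lex-optimal cycle, and hence a bottleneck-optimal cycle, in the class of each of them. A lex-optimal basis of $\mathsf H_d$ can be computed within the same bound.
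\end{theorem}

\begin{proof}
For a subspace $W$ of the $d$-chains, let $\Low(W)$ be the set of pivots of its non-zero elements. This set has $\dim W$ elements, and restriction to these coordinates is injective on $W$. So every coset of $W$ contains exactly one chain $y$ that vanishes on $\Low(W)$. This chain is the smallest in its coset. Indeed, for $0\ne w\in W$, the chains $y$ and $y+w$ agree above $\low(w)$, and only $y+w$ is non-zero at $\low(w)$.

Reduce $A=\partial_{d+1}$, with its rows ordered by weight. Let $Q$ index the non-zero columns of the reduced matrix and let $P$ be the set of their pivots. Then $P=\Low(\mathsf B_d)$, and the columns $A[\,\cdot\,,Q]$ form a basis of $\mathsf B_d$. Hence $A[P,Q]$ is nonsingular, and the lex-optimal cycle homologous to $\zeta$ is
\[
  \zeta-A[\,\cdot\,,Q]\;A[P,Q]^{-1}\,\zeta[P].
\]
The matrix $A[P,Q]$ is sparse. After padding it with an identity block, Corollary~\ref{c:linalg} applies its inverse to all the given cycles at once. The remaining multiplications cost $\Ot(n^2)$.

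For the basis, compute the reduction $R=\partial_dV$, with the columns ordered by weight. The columns $V_j$ with $R_j=0$ form a basis of $\mathsf Z_d$, and $\low(V_j)=j$. Thus $\Low(\mathsf Z_d)=\{j:R_j=0\}$. Let $e_1<\dots<e_\beta$ be the elements of $\Low(\mathsf Z_d)\setminus P$, so that $\beta=\dim\mathsf H_d$. We claim that $V_{e_1},\dots,V_{e_\beta}$ is a lex-optimal basis.

Fix $i$ and let $W=\mathsf B_d+\spn(V_{e_1},\dots,V_{e_{i-1}})$. Counting dimensions shows that $\Low(W)=P\cup\{e_1,\dots,e_{i-1}\}$, so $V_{e_i}\notin W$. Let $y$ be a smallest cycle outside $W$. It is the smallest chain in its coset, so it vanishes on $\Low(W)$ and has $\low(y)\ge e_i$. Comparison with $V_{e_i}$ gives $\low(y)=e_i$. Now $y$ vanishes on $\Low(\mathsf Z_d)\setminus\{e_i\}$, and so does $V_{e_i}$ by~\eqref{e:positive}. A cycle is determined by its coordinates in $\Low(\mathsf Z_d)$, so $y$ is a non-zero multiple of $V_{e_i}$. This proves the claim.
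\end{proof}

\begin{corollary}\label{c:pers}
For a filtration of a simplicial complex $\cpx$ of size $n$, the persistence diagrams in all dimensions, a representative cycle for every interval, and the Betti numbers of $\cpx$ can be computed deterministically in $\Ot(n^{2+\theta})$ operations. The same holds for the sub-level sets of a simplex-wise linear function on $\cpx$.
\end{corollary}

\begin{proof}
Refine the filtration so that it adds one simplex at a time, and let $A$ be the full boundary matrix in this order. Theorem~\ref{t:main} gives $R=AV$, where $V$ is unit upper triangular and the non-zero columns of $R$ have distinct pivots.

Any such decomposition determines the persistent homology as follows~\cite{EH10,MS24}. A non-zero column $R_j$ gives the interval $[\low R_j,j)$, with representative $R_j$. An index $i$ with $R_i=0$ that is not a pivot of $R$ gives the interval $[i,\infty)$, with representative $V_i$. The Betti numbers count the infinite intervals. For a simplex-wise linear function we use its lower-star filtration, which is obtained by sorting and has the same persistent homology as the sub-level sets~\cite{EH10}.
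\end{proof}

Dey and Hou~\cite{DH22} convert a zigzag filtration with $n$ insertions and deletions of simplices, in near-linear time, into an ordinary filtration of a cell complex with $O(n)$ cells. Its boundary matrix has $\Ot(n)$ non-zeros, and its barcode determines the zigzag barcode. So zigzag barcodes can also be computed deterministically in $\Ot(n^{2+\theta})$ operations.

The saving persists when a boundary matrix has many more columns than rows, as is common for Vietoris--Rips complexes.

\begin{corollary}
Let $A$ have $a$ rows and $b\ge a$ columns, with $\Ot(1)$ non-zeros in each column. Its reduction, with $V$ stored as a sparse matrix, can be computed deterministically in $\Ot(b\,a^{1+\theta})$ operations.
\end{corollary}

\begin{proof}
By~\eqref{e:positive}, a column $i$ with $R_i=0$ is not used in the reduction of any other column. By uniqueness, deleting it from $A$ leaves the other columns of the reduction unchanged. We therefore process the columns in consecutive groups of $a$. Each group is reduced together with those earlier columns of $A$ for which $R_i\ne0$, of which there are at most $a$. This takes $\lceil b/a\rceil$ applications of Theorem~\ref{t:main} to sparse matrices of order at most $2a$.
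\end{proof}

Dense elimination takes $O(b\,a^{\omega-1})$ operations here, and again $1+\theta<\omega-1$. It remains open whether the rank of a sparse matrix, and with it the Betti numbers of a complex, can be computed deterministically in $n^{2+o(1)}$ time.

\end{document}
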